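# Complete quotients: a classification, a converse to the Hilbert–Mumford criterion, and a counterexample to the moment measure conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a connected reductive group acting on an arbitrary complex variety, we classify the invariant open subsets on which the action is proper with complete orbit space. They are the lattice points of a polytope. For a torus, we compute this polytope from a finite simplicial complex, which solves the problem posed in Hausen's paper on affine torus actions. We then prove that every complete good torus quotient of a smooth complete variety, projective or not, is defined by a Hilbert–Mumford criterion. Finally, we disprove the moment measure conjecture of Białynicki-Birula and Sommese for normal projective varieties.

## 1. Introduction

Varieties are irreducible and separated. The ground field is ℂ, except in Theorem C and Sections 3 and 5, where it is any algebraically closed field.

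Let a connected reductive group G act on a variety X. Call U ⊂ X **cocompact** if U is nonempty, invariant and Zariski open, G acts properly on U, and U/G is compact. Then U/G is a complete algebraic space [KeM]. For an effective torus action on a normal variety, these are exactly the open sets that admit a geometric quotient with a complete orbit variety ([GIT, Prop. 0.8], [Su]). Describing all of them is the open problem with which [Ha] begins.

### Previous results

For a torus T, the problem was solved in rank one for normal complete X [BS83] and in rank two for smooth projective X [BS85]. It was also solved for linear actions [BSw] and for normal affine X [Ha].

Białynicki-Birula and Sommese proposed a general answer. Let cell(x) be the set of connected components of X^T that meet the closure of Tx. Their *moment measure conjecture* ([BS87, (1.3), (1.4)], see also [HZ, §§1–2]) concerns normal projective X. It says that every invariant open set with a complete geometric or good quotient has the form

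$$U_{(m)}=\{x : m(\operatorname{cell}(x'))=1\text{ for some }x'\in\overline{Tx}\},\tag{1}$$

where m is a {0,1}-valued function on cells that satisfies an additivity condition.

The strongest result so far is due to Heinloth and Zhang [HZ]. They proved the conjecture for smooth complete X carrying a line bundle that is ample on orbit closures. They expected that the normal case would follow by resolution of singularities.

For reductive G, there are only finitely many complete quotients [BB98, Z1]. The note [Z1] also announces a description by valuative conditions on strata. Zhang [Z2] proved that if U is invariant under the normalizer of a maximal torus T and has a complete good T-quotient, then ⋂ gU is open and has a complete good G-quotient. Not every complete G-quotient arises this way (see §6.2).

### The classification

Let d = dim G, and let X° ⊂ X be the open set of points with finite stabilizer. We assume X° ≠ ∅. Orbits are closed in X°, so each orbit map a_x : G → X° is finite.

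If G_c is a maximal compact subgroup, then G is homeomorphic to G_c × ℝ^d. Hence H^d_c(G,ℤ) ≅ ℤ, and we fix such an isomorphism. Each u ∈ H^d_c(X°,ℤ) then defines a function

$$\nu_u:X^\circ\to\mathbb Z,\qquad \nu_u(x)=a_x^*u .$$

Let Λ(X) be the group of these functions. We will see that they are all constant on the strata of one finite stratification. So Λ(X) is a lattice, and each ν in its real span has a generic value ν(gen). Put

$$P(X)=\{\nu\in\Lambda(X)_{\mathbb R} : \nu\ge0,\ \nu(\mathrm{gen})=1\}.$$

**Theorem A.** *The set P(X) is a rational polytope, possibly empty. The map U ↦ 1_U is a bijection from the cocompact subsets of X onto P(X) ∩ Λ(X). These lattice points are exactly the nonzero {0,1}-valued functions in Λ(X)_ℝ.*

Here X need not be smooth, normal, complete or quasi-projective.

For tori the answer becomes combinatorial. Let T have rank r ≥ 1 and act effectively on a complete normal variety Y. Let 𝒫 be the finite poset of connected components of the fixed loci Y^S, where S runs through the nontrivial subtori. Let |𝒫| be its order complex.

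For y ∈ Y°, the boundary of the orbit Ty traces out a sphere in |𝒫| (see §3). We denote its class by

$$\sigma(y)\in\widetilde H_{r-1}(|\mathcal P|,\mathbb Q).$$

Only finitely many classes occur. With W denoting Deligne's weight filtration, consider the condition

$$W_0H^r(Y,\mathbb Q)=0,\qquad W_0H^j(F,\mathbb Q)=0\quad\text{for }F\in\mathcal P,\ 0<j<r.\tag{W}$$

It holds if Y is smooth. It also holds if r = 1, because H¹ of a normal variety injects into H¹ of a resolution.

**Theorem B.**

1. *Assume (W). A nonempty subset U ⊂ Y° is cocompact if and only if there is a class $c\in\widetilde H^{r-1}(|\mathcal P|,\mathbb Q)$ such that*
$$1_U(y)=\langle c,\sigma(y)\rangle\quad\text{for all }y\in Y^\circ .$$
2. *Let X be any variety with an effective T-action. Choose an equivariant proper birational morphism f : Y′ → X, with Y′ invariant and open in a smooth complete T-variety Y. Then U ↦ f⁻¹(U) is a bijection from the cocompact subsets of X onto those sets in part 1 that are unions of fibres of f.*

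Such an f exists by equivariant completion [Su] and equivariant resolution. So Theorem B solves the problem of [Ha] for every complex T-variety.

### A converse to the Hilbert–Mumford criterion

Let Y be a smooth complete T-variety and λ a one-parameter subgroup. The **λ-cell** of y is the set of points y′ such that the limits of λ(t)y′ and λ(t)y, as t → 0, lie in the same connected component of Y^λ. These are the Białynicki-Birula cells.

Mumford's criterion shows that the unstable locus of an ample linearization is a union of such cells. We prove that completeness of the quotient alone forces this.

**Theorem C.** *Let Y be a smooth complete T-variety over an algebraically closed field. There are one-parameter subgroups λ₁,…,λ_m, each with fixed locus Y^T, such that the following holds.*

*Let f : Y → X be an equivariant morphism to any T-variety. Let U ⊂ X be an invariant open set with a good quotient onto a complete variety, and put V = f⁻¹(U). Then*

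$$y\in V\iff\text{for every }i,\text{ the }\lambda_i\text{-cell of }y\text{ meets }V.$$

*In particular, Y∖V is a union of Białynicki-Birula cells.*

Take f to be the identity. Then U is determined by one sign for each pair (λ_i, F), with F a component of Y^T. A point lies in U exactly when all its limits have positive sign.

By [HZ], membership in U depends only on the whole tuple of limit components. Theorem C says that it can be tested on each one-parameter subgroup separately, and it needs no line bundle. For singular complete X in characteristic zero, it shows that X∖U is a union of images of cells of any equivariant resolution.

### Counterexamples

**Theorem D.**

1. *The moment measure conjecture is false, in both its geometric and its good version. It fails for a rank two torus acting on a normal projective threefold. It also fails on locally factorial projective varieties.*
2. *Theorem C does not extend to PGL₂. There are a smooth projective PGL₂-fourfold X, a cocompact set V ⊂ X and a point x ∉ V such that the λ-cell of x meets V for every one-parameter subgroup λ of PGL₂.*

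**Scope and credit.** Theorems A and B classify geometric quotients with finite stabilizers. For general good quotients, Theorem C gives the form of U but does not decide which unions of cells occur.

The idea of detecting U by a cohomology class comes from [HZ], where the top cohomology of a smooth quotient stack is used. Theorem A uses a different group, removes smoothness, and determines exactly which classes occur. The polytope P(X) is modelled on the polytope of all triangulations [DHSS].

## 2. Proof of Theorem A

Since G is connected, translations act trivially on H^d_c(G,ℤ). So each ν_u is G-invariant.

We use the following construction twice. Let Z → X° × S be a finite morphism, and let p : Z → S be the projection. Pullback gives a map from the constant sheaf with fibre H^d_c(X°,ℤ) to R^d p_!ℤ. Thus u defines a section of R^d p_!ℤ. Its value at s is the pullback of u to the fibre Z_s.

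**Lemma 2.1.** *There is a finite stratification of X° on whose strata all the ν_u are constant.*

*Proof.* Let S ⊂ X° be an irreducible locally closed subvariety. The morphism

$$G\times S\to X^\circ\times S,\qquad (g,s)\mapsto(gs,s)$$

is finite over the generic point of S, hence over a dense open subset S′. Over S′, the function ν_u is a section of the constant sheaf R^d p_!ℤ = ℤ, so it is constant. Conclude by noetherian induction. ∎

Below, (C,0) is a smooth pointed curve, which we shrink freely around 0, and C* = C∖{0}.

**Lemma 2.2.** *Let γ : C\* → X° be a morphism. After a finite base change, there are morphisms g₁,…,g_ℓ : C\* → G, with ℓ ≥ 0, such that each g_iγ has a limit x_i ∈ X° at 0 and the following hold.*

*(a) For g : C\* → G, the curve gγ has a limit in X° if and only if g g_i⁻¹ extends over 0 for some i. This i is unique, and the limit lies in Gx_i.*

*(b) For all ν ∈ Λ(X)_ℝ and all t ≠ 0 near 0,*

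$$\nu(\gamma(t))=\nu(x_1)+\dots+\nu(x_\ell).\tag{2}$$

*Proof.* As in Lemma 2.1, we may assume that

$$G\times C^*\to X^\circ\times C^*,\qquad (g,t)\mapsto(g\gamma(t),t)$$

is finite. Let Z be the normalization of X° × C in G × C*. It is a normal G-variety, finite over X° × C. The projection p : Z → C is flat, and p⁻¹(C*) = G × C*.

The fibre Z₀ is empty or of pure dimension d, and its points have finite stabilizers. So it is a disjoint union of finitely many orbits, say ℓ of them.

Make a base change whose ramification index is divisible by the multiplicities of these orbits, and normalize again. By Abhyankar's lemma, the new fibre Z₀ is generically reduced. By homogeneity it is smooth, so p is smooth. After an étale base change, the i-th orbit of Z₀ meets a section s_i. Over C*, write s_i(t) = (g_i(t),t).

The morphism G × C → Z, (g,t) ↦ g s_i(t), is birational and quasi-finite. By Zariski's main theorem it is an open immersion. Its image Z^i is the union of p⁻¹(C*) and the i-th orbit of Z₀.

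Since Z is finite over X° × C, the curve gγ has a limit in X° exactly when t ↦ (g(t),t) extends to a section of p. Such a section lies in exactly one Z^i. This proves (a).

For (b) we may take ν = ν_u. Extension by zero gives a map of sheaves

$$\mathbb Z_C^{\ \ell}=\bigoplus_i R^d(p|_{Z^i})_!\mathbb Z\longrightarrow R^dp_!\mathbb Z .$$

It is an isomorphism on the stalk at 0. On every other stalk it is the sum map ℤ^ℓ → ℤ. The section defined by u has the same germ at 0 as the image of the constant section (ν(x₁),…,ν(x_ℓ)). The two sections therefore agree near 0, which gives (2). ∎

**P(X) is a polytope.** Let ν ∈ Λ(X)_ℝ be nonnegative, and let γ : C → X° be a curve. Lemma 2.2 gives

$$\nu(\gamma(0))\le\nu(\gamma(t))\quad\text{for }t\text{ near }0.\tag{3}$$

Every point of X° lies on a curve that meets the generic stratum. Hence 0 ≤ ν ≤ ν(gen). So P(X) is bounded, and by Lemma 2.1 it is a rational polytope. Its lattice points are {0,1}-valued.

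**A {0,1}-valued function defines a cocompact set.** Let ν = 1_U ∈ Λ(X)_ℝ with U ≠ ∅. The set U is invariant and constructible. By (3) it is open. For any γ : C* → U, equation (2) says that exactly one of the x_i lies in U.

Suppose that γ and gγ both have limits in U. By (a), after a base change, both g_i⁻¹ and g g_i⁻¹ extend over 0 for this same index i. Hence g extends over 0. By the curve criterion for properness, the action map G × U → U × U is proper.

So U/G is a separated algebraic space of finite type. A punctured curve in U/G lifts to U after a finite base change, and a translate of the lift has a limit in U. Hence U/G is complete.

**A cocompact set defines a lattice point.** Let U be cocompact. Abels' theorem [Ab] applies to a proper action of a connected Lie group on a locally compact space with paracompact orbit space. It gives a continuous equivariant map

$$\varphi:U\to G/G_c\cong\mathbb R^d.$$

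This map is proper. Indeed, write U = GD with D compact. For compact E ⊂ G/G_c, the set φ⁻¹(E) is closed and is contained in the compact set {g : gφ(D) ∩ E ≠ ∅}·D.

Let e ∈ H^d_c(G/G_c,ℤ) be the generator that pulls back to 1 ∈ H^d_c(G,ℤ). Let u ∈ H^d_c(X°,ℤ) be the extension by zero of φ*e.

For x ∈ U, the map φ∘a_x is a right translation followed by the projection G → G/G_c. So ν_u(x) = 1. For x ∉ U, the orbit misses U, so ν_u(x) = 0. Thus 1_U = ν_u lies in P(X) ∩ Λ(X). ∎

## 3. Limits under one-parameter subgroups

Let Y be a complete normal T-variety. Let M and N be the character and cocharacter lattices of T. A function h is *semi-invariant of weight χ* if h(ty) = χ(t)h(y).

By [Su], Y is covered by finitely many invariant affine open sets, which we call *charts*. In each chart, fix finitely many semi-invariant generators of the coordinate ring. Choose a smooth complete fan Σ in N_ℝ such that the weight of every generator has constant sign (+, 0 or −) on the relative interior τ° of every cone τ ∈ Σ.

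Let λ ∈ τ° ∩ N. The limit of λ(t)y lies in a given chart exactly when y lies in that chart and all generators with weight negative on τ° vanish at y. The limit is then obtained by setting the generators with weight positive on τ° to zero. So the limit y_τ and the fixed locus Y^τ := Y^λ depend only on τ. If τ is maximal, then Y^τ = Y^T.

Let τ be a face of τ′. A weight that is positive or negative on τ° has the same sign on τ′°. Hence:

- a chart containing y_{τ′} also contains y and y_τ;
- (y_τ)_{τ′} = y_{τ′} and Y^{τ′} ⊂ Y^τ.

Let F_τ(y) be the connected component of Y^τ that contains y_τ. Then τ ↦ F_τ(y) is an order-reversing map from the nonzero cones of Σ to 𝒫. On order complexes it gives a map

$$\sigma_y:S^{r-1}\to|\mathcal P|.$$

We fix an orientation of N_ℝ and let σ(y) be the image of the reduced fundamental class.

The same description shows that the orbit map of y extends to the toric variety Z_Σ. This extension sends the orbit closure associated with τ into F_τ(y).

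## 4. Proof of Theorem B

Cohomology in this section has rational coefficients. For part 1, by Theorem A it suffices to prove

$$\Lambda(Y)_{\mathbb Q}=\{\,y\mapsto\langle c,\sigma(y)\rangle \;:\; c\in\widetilde H^{r-1}(|\mathcal P|)\,\}.\tag{4}$$

We use two facts from [De]. Morphisms of mixed Hodge structures are strict for W. The spectral sequence of a simplicial variety is a spectral sequence of mixed Hodge structures.

**Only weight zero contributes.** Choose a point y_j in each stratum of Lemma 2.1. The map

$$(a_{y_j}^*)_j:H^r_c(Y^\circ)\to\bigoplus_jH^r_c(T)$$

is a morphism of mixed Hodge structures. Its target has pure weight zero, because H^r_c(T) = H¹_c(ℂ*)^{⊗r}. By strictness, every function in Λ(Y)_ℚ comes from W₀H^r_c(Y°).

Put D = Y∖Y°, which is the union of all F ∈ 𝒫. Consider the exact sequence

$$H^{r-1}(D)\xrightarrow{\ \delta\ }H^r_c(Y^\circ)\to H^r(Y).$$

By (W), we get W₀H^r_c(Y°) = δ(W₀H^{r−1}(D)).

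**Weight zero is combinatorial.** Let

$$\widetilde D=\bigcup_{F_0\subsetneq\dots\subsetneq F_p}F_0\times[F_0,\dots,F_p]\ \subset\ D\times|\mathcal P|.$$

For z ∈ D, the elements of 𝒫 that contain z have a least member. It is the component through z of the fixed locus of the connected stabilizer of z. So the proper map $\widetilde D\to D$ has cones as fibres and induces an isomorphism on cohomology. The second projection therefore gives a map

$$\varepsilon:H^*(|\mathcal P|)\to H^*(D).$$

This is the edge map of the spectral sequence

$$E_1^{p,q}=\bigoplus_{F_0\subsetneq\dots\subsetneq F_p}H^q(F_0)\ \Longrightarrow\ H^{p+q}(D).$$

By (W), the terms with 0 < q < r have no weight zero part. Hence ε maps H^{r−1}(|𝒫|) onto W₀H^{r−1}(D). When r = 1, δ kills the constants. So in all cases we obtain a surjection

$$\delta\varepsilon:\widetilde H^{r-1}(|\mathcal P|)\twoheadrightarrow W_0H^r_c(Y^\circ).$$

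**Evaluation on an orbit.** Apply the same construction to the smooth complete toric variety Z_Σ. Its poset consists of the proper orbit closures, and its order complex is S^{r−1}. We obtain a surjection

$$\mathbb Q=\widetilde H^{r-1}(S^{r-1})\to H^r_c(T)=\mathbb Q.$$

This is multiplication by some κ ≠ 0.

For y ∈ Y°, the extended orbit map Z_Σ → Y is compatible with the two boundary coverings through the map τ ↦ F_τ(y). Naturality of δ and ε gives

$$a_y^*(\delta\varepsilon\,c)=\kappa\,\langle c,\sigma(y)\rangle .$$

Since κ does not depend on y, this proves (4) and part 1.

**Part 2.** We must show that U ⊂ X is cocompact if and only if f⁻¹(U) is. The map f is equivariant, proper and surjective. So U is invariant and open if and only if f⁻¹(U) is.

For compact E ⊂ U, the set f⁻¹(E) is compact, and

$$\{t:tE\cap E\ne\emptyset\}=\{t:t\,f^{-1}(E)\cap f^{-1}(E)\neq\emptyset\}.$$

Every compact subset of f⁻¹(U) lies in some f⁻¹(E). So one action is proper if and only if the other is. Finally, TE = U if and only if T·f⁻¹(E) = f⁻¹(U). So one quotient is compact if and only if the other is. ∎

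## 5. Proof of Theorem C

Let k be the ground field, and use the notation of §3. Let C₁,…,C_m be the maximal cones of Σ, and choose λ_i ∈ C_i° ∩ N.

If y ∈ V, then every cell of y meets V. Conversely, assume that the λ_i-cell of y meets V for every i. We will show that V meets the closure of Ty. Since V is open and invariant, this gives y ∈ V.

The plan is to build a simplex of valuations centred at y. Completeness of the quotient assigns to each valuation a convex set of directions in N_ℝ that move its centre into V. A fixed point theorem then yields a valuation lying very close to the attracting set of its own direction. Moving in that direction keeps the centre in the closure of Ty.

### Step 1. A formal germ adapted to all attracting sets

For each τ ∈ Σ, choose a chart Y_τ that contains y_τ. Let A_τ ⊂ Y_τ be the closed subscheme cut out by the generators with weight negative on τ°. This is the attracting scheme of the chart, and it contains y.

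We use the following standard facts [BB73, He]. Since Y is smooth, A_τ is smooth. Each cell of Y is a smooth irreducible locally closed subvariety, and the limit map on it is a morphism.

The germ of A_τ at y does not depend on the chart. Indeed, for two charts containing y_τ, the points whose limit lies in both form an open neighbourhood of y in each attracting scheme. If τ is a face of τ′, we may compute both germs in Y_{τ′}. This shows that

$$(A_{\tau'},y)\subset(A_\tau,y).$$

For τ = 0, the germ is that of Y.

Put

$$I(\tau)=\{i:\tau\subset C_i\},\qquad R=k[[t_1,\dots,t_m]],\qquad R_I=R/(t_i:i\notin I).$$

**Lemma 5.1.** *There is a morphism ψ : Spec R → Y sending the closed point to y such that:*

*(a) for every τ ∈ Σ, it maps Spec R_{I(τ)} into A_τ;*

*(b) it maps the generic point of each coordinate axis into V.*

*Proof.* We construct compatible local homomorphisms

$$\psi_\tau:\widehat{\mathcal O}_{A_\tau,y}\to R_{I(\tau)}$$

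by descending induction on dim τ.

The λ_i-cell of y is irreducible and meets V. So it contains a formal arc through y whose generic point lies in V. This arc lies in A_{C_i}, and it defines ψ_{C_i}.

Now let τ be non-maximal, and suppose that ψ_{τ′} is defined for all τ′ ⊋ τ. Take two such cones τ′ and τ″. The set I(τ′) ∩ I(τ″) is either empty or equal to I(ρ), where ρ is the smallest cone containing both. In either case the two homomorphisms agree in R_{I(τ′)∩I(τ″)}.

Power series on coordinate subspaces that agree on pairwise intersections glue to their reduced union, as one sees monomial by monomial. We therefore obtain a local homomorphism

$$\widehat{\mathcal O}_{A_\tau,y}\to R_{I(\tau)}\Big/\bigcap_{\tau'\supsetneq\tau}\ker\big(R_{I(\tau)}\to R_{I(\tau')}\big).$$

The source is a power series ring, so this homomorphism lifts to R_{I(τ)}. We take a lift as ψ_τ. At τ = 0 we obtain ψ. ∎

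Let K = Frac R, and let η ∈ Y(K) be the point given by ψ. By (b), η lies in V.

For ω ∈ ℝ^m with all ω_i > 0, let v_ω be the monomial valuation of K with v_ω(t_i) = ω_i. On a nonzero element of R, it is the minimum of finitely many linear functions of ω. So ω ↦ v_ω(g) is continuous for each g ∈ K*.

### Step 2. The directions that lead into V

Let q : U → Q be the good quotient. Cover Q by finitely many affine open sets Q_α, and discard those that do not contain qf(η). Put U_α = q⁻¹(Q_α). This set is affine, and 𝒪(U_α)^T = 𝒪(Q_α).

We evaluate v_ω on functions on U_α by pulling them back to K, with v_ω(0) = ∞. Define

$$\Pi_\alpha(\omega)=\{b\in N_{\mathbb R}: v_\omega(g)+\langle\chi_g,b\rangle\ge0\text{ for all semi-invariant }g\in\mathcal O(U_\alpha)\},$$

where χ_g is the weight of g. It suffices to impose these inequalities on a fixed finite set of semi-invariant generators g_j, omitting those that pull back to zero. Put

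$$\Pi(\omega)=\bigcup_\alpha\Pi_\alpha(\omega).$$

Fix a Euclidean norm on N_ℝ and the dual norm on M_ℝ.

**Lemma 5.2.** *The set Π(ω) is nonempty and convex, and the graph of ω ↦ Π(ω) is closed. There is a constant B₀, independent of ω, such that Π(ω) contains a point of norm at most B₀·min_i ω_i.*

*Proof.* The graph is a finite union of sets defined by finitely many continuous weak inequalities. So it is closed.

*Nonemptiness and convexity.* Since Q is complete, v_ω has a unique centre c(ω) on Q.

By Farkas' lemma, Π_α(ω) is empty exactly when there are n_j ≥ 0 with

$$\sum n_j\chi_{g_j}=0,\qquad\sum n_jv_\omega(g_j)<0.$$

The weights are integral, so the n_j can be taken to be integers. Invariant monomials in the generators span 𝒪(Q_α). Hence Π_α(ω) ≠ ∅ exactly when v_ω ≥ 0 on 𝒪(Q_α), that is, when c(ω) ∈ Q_α.

Suppose that c(ω) ∈ Q_α ∩ Q_β. Choose a neighbourhood of c(ω) that is a principal open set in both. Inverting an invariant function of valuation zero does not change the system of inequalities. So Π_α(ω) = Π_β(ω). Thus Π(ω) is a single nonempty convex polyhedron.

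*The bound.* By Lemma 5.1(b), for each i there is h_i ∈ R that does not vanish identically on the i-th axis and satisfies D(h_i) ⊂ ψ⁻¹(V). The series h_i contains a monomial t_i^{e_i}. Hence

$$v_\omega(h_i)\le e_i\,\omega_i.$$

Let R_α ⊂ K be the subring generated by R and the image of 𝒪(Q_α). Since Q is separated, the graph of D(h_i) → Q is closed. So the preimage of Q_α in D(h_i) is a closed subscheme of the affine scheme D(h_i) × Q_α. It is therefore affine, with coordinate ring R_α[1/h_i].

This preimage maps to U_α. So there is an integer n with h_i^n g_j ∈ R_α for all i, all α and all generators g_j of 𝒪(U_α).

If c(ω) ∈ Q_α, then v_ω ≥ 0 on R_α. In that case v_ω(g_j) ≥ −n e_i ω_i for every i, and so

$$-v_\omega(g_j)\le n\,(\max_ie_i)\,\min_i\omega_i.$$

We now apply Hoffman's bound [Ho]. For fixed linear forms χ_j, there is a constant H such that every solvable system ⟨χ_j,b⟩ ≥ c_j has a solution of norm at most H·max(0, max_j c_j). Since there are finitely many α, this gives B₀. ∎

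### Step 3. The fixed point

Let 𝔹 ⊂ N_ℝ be the closed ball of radius B = mB₀ about the origin. Choose L ≥ 1 such that L > B‖χ‖ for the weight χ of every generator of every chart.

Let Δ be the standard simplex in ℝ^m. For a ∈ Δ, put

$$\omega_i(a)=\min(L,\,1/a_i),\qquad\text{where }1/0=\infty.$$

This is continuous in a. Some a_i is at least 1/m, so min_i ω_i(a) ≤ m. Define a correspondence from Δ × 𝔹 to itself by

$$(a,b)\longmapsto\{a'\in\Delta:a'_i=0\text{ whenever }b\notin C_i\}\times\big(\Pi(\omega(a))\cap\mathbb B\big).$$

The cones C_i are closed and cover N_ℝ. Together with Lemma 5.2, this shows that the correspondence has a closed graph and nonempty compact convex values. By Kakutani's theorem it has a fixed point (a,b).

Put ω = ω(a), and let τ be the cone with b ∈ τ°. Then

$$b\in\Pi(\omega),\qquad\|b\|\le B,\qquad\omega_i=L\ \text{ for all }i\notin I(\tau).\tag{5}$$

### Step 4. Conclusion

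Extend v_ω to the field K′ = Frac K[M] by

$$v\Big(\sum c_\chi\chi\Big)=\min_\chi\big(v_\omega(c_\chi)+\langle\chi,b\rangle\big).$$

Let s ∈ T(K′) be the tautological point, and put η′ = sη ∈ Y_τ(K′). For a semi-invariant h ∈ 𝒪(Y_τ) of weight χ, we have

$$v(h(\eta'))=v_\omega(\psi^*h)+\langle\chi,b\rangle.\tag{6}$$

Suppose that h is a generator with ⟨χ,b⟩ < 0. Then h vanishes on A_τ. By Lemma 5.1(a), ψ*h lies in the ideal (t_i : i ∉ I(τ)). By (5), the value (6) is at least L − B‖χ‖ > 0. For every other generator, (6) is clearly nonnegative. So η′ has a centre z ∈ Y_τ with respect to v.

We claim that z lies in the closure of Ty. The ideal of this closure in Y_τ is spanned by the semi-invariants h with h(y) = 0. Let h be one of them, of weight χ.

- If ⟨χ,b⟩ ≥ 0, then (6) is positive, because ψ*h lies in the maximal ideal of R.
- If ⟨χ,b⟩ < 0, then h lies in the ideal generated by the generators with weight negative on b. So (6) is again positive.

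This proves the claim.

On the other hand, b ∈ Π_α(ω) for some α. This says precisely that f(η′) has a centre in U_α. Since X is separated, that centre is f(z). Hence z ∈ V, and V meets the closure of Ty. ∎

## 6. Proof of Theorem D

### 6.1. The moment measure conjecture

Let n ≥ 1, and write y = (y₁,…,y_n) and z = (z₁,…,z_n). Let F(y,z) be a form of bidegree (2,2) that defines a smooth hypersurface in ℙ^{n−1} × ℙ^{n−1}. For n = 1, take F = y²z². Let X be the double cover of ℙ^{2n+1} given by

$$X:\quad w^2=(x_0x_1)^2+F(y,z)\qquad\text{in }\mathbb P(1,\dots,1,2).$$

At a singular point of the branch quartic we have x₀x₁ = 0, and also y = 0 or z = 0. This locus has codimension n+1 ≥ 2 in ℙ^{2n+1}. So the quartic is reduced, and X is an irreducible normal projective variety of dimension 2n+1.

For n ≥ 3, X is a local complete intersection whose singular locus has codimension at least four. It is then locally factorial [SGA2, XI, 3.14].

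Let T = (ℂ*)² act by

$$(s,t)\cdot(x_0,x_1,y,z,w)=(x_0,\ sx_1,\ ty,\ st^{-1}z,\ sw).$$

The fixed locus in ℙ^{2n+1} consists of the four projectivized weight spaces, and all of them lie in the branch quartic. So the involution ι : w ↦ −w commutes with T and fixes X^T pointwise. It follows that cell(ιx) = cell(x) for all x. **Every set of the form (1) is therefore ι-invariant.** We construct a cocompact set that is not.

Work in the affine chart x₀ = 1, and write x = x₁. Let U be the complement in this chart of

$$\{y=0,\ w=x\}\ \cup\ \{z=0,\ w=-x\}.$$

If y = 0 or z = 0, then w = ±x. Hence

$$U=\{y\ne0,\ z\ne0\}\ \cup\ \{y\neq0,\ z=0,\ w=x\ne0\}\ \cup\ \{y=0,\ z\neq0,\ w=-x\ne0\}.$$

The torus acts freely on U, and ιU ≠ U.

To prove that U is cocompact, let O be a discrete valuation ring over ℂ with fraction field K and valuation v. Take a point of U(K). By the valuative criteria, it suffices to show that exactly one class in T(K)/T(O) moves this point into U(O). Put

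$$\alpha=\min(v(x),v(w)),\qquad\beta=\min_i v(y_i),\qquad\gamma=\min_i v(z_i).$$

The number min(α, β+γ) is finite, and it equals zero for points of U(O). Acting by (s,t) adds v(s) to it. So v(s) is determined, and we may assume that min(α, β+γ) = 0. It remains to determine v(t).

*Case β+γ = 0.* Integrality forces v(t) = −β. The reduction then has y ≠ 0 and z ≠ 0, so it lies in U.

*Case β+γ > 0.* Here α = 0 and v(F(y,z)) > 0. So the residues satisfy $\bar w=\pm\bar x\ne0$, and the sign does not depend on t. The reductions of y and z cannot both be nonzero.

If $\bar w=\bar x$, the reduction lies in U exactly when y has nonzero reduction. Moreover y ≠ 0 over K, since y = 0 would force w = −x. So v(t) = −β is the unique solution. If $\bar w=-\bar x$, the symmetric argument gives v(t) = γ.

Thus U has a complete geometric quotient, but U is not of the form (1). A geometric quotient is a good quotient, so both versions of the conjecture fail. Taking n = 1 gives the threefold, and n ≥ 3 gives locally factorial examples. ∎

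Theorem B explains the failure. The fixed locus of the subtorus {s = 1} has a connected component {y = z = 0}. It consists of two rational curves meeting in two points. The resulting loop has weight zero, so (W) fails.

### 6.2. The group PGL₂

Let G = PGL₂ act by left multiplication on ℙ³ = ℙ(Mat₂). Let Q be the quadric det = 0. Blow up the invariant line in Q consisting of the matrices with zero second column, and call the result Ḡ. Let E be the exceptional divisor and Q′ the strict transform of Q. The pullback of Q is Q′ + E, and O = Q′ ∩ E is a closed orbit.

No one-parameter subgroup has its limit in O. Indeed, a nontrivial one is conjugate to diag(1,tⁿ) with n > 0. So it parametrizes a line that meets Q transversally at the limit point. The lift of this line cannot pass through both Q′ and E there.

In contrast, the curve

$$g(t)=\begin{pmatrix}1&t\\0&t^2\end{pmatrix}$$

has contact order one with both E and Q′ at t = 0. Its limit lies in O.

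Let V be the principal G-bundle over ℙ¹ obtained by gluing G × 𝔸¹ to G × (ℙ¹∖{0}) along (h,t) ↦ (h g(t),t). The inclusion of the second chart extends to an equivariant birational morphism

$$V\to\bar G\times\mathbb P^1.$$

It contracts the fibre V₀ to O × {0}.

Repeatedly blow up the centre of the divisor V₀ on the target. By Zariski's lemma [KoM, Lemma 2.45], after finitely many steps the rational map from V is a local isomorphism at the generic point of V₀. Then resolve singularities equivariantly, without changing the smooth locus. This gives a smooth projective G-variety X that agrees with Ḡ × ℙ¹ outside O × {0}.

The map V ⇢ X is a local isomorphism on V∖V₀ and at the generic point of V₀. Since V₀ is a single orbit, equivariance makes it a local isomorphism everywhere. Being birational, it is an open immersion. So V is cocompact in X, with quotient ℙ¹.

The point x = (1,0) ∈ G × ℙ¹ ⊂ X is not in V. Let λ be any one-parameter subgroup, and let z ∈ Ḡ∖O be its limit. The connected curve {z} × ℙ¹ lies in X^λ. It contains the limits of both x and (1,1) ∈ V. Hence the λ-cell of x meets V. ∎

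This also shows that V is not of the form ⋂ gU for any U with a complete good quotient by a maximal torus. Such a U would contain V. By Theorem C it would then contain the whole orbit Gx, which would force x ∈ V.
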